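\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bS}{\mathbf{S}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fSh}{\mathfrak{Sh}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Fun}{\mathrm{Fun}}
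\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Shv}{\mathrm{Shv}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\lng}{\langle}
\newcommand{\rng}{\rangle}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[The splitting of Floer homotopy types]{Sheaves of spectra, stratified Morse theory and the splitting of Floer homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Microlocal sheaf theory attaches Floer homotopy types, wrapped or not, to exact Lagrangians in the cotangent bundle of an $n$-manifold. We prove that they all become wedges of Moore spectra once the primes $p<n/2+3$ are inverted, although their cells can occupy infinitely many dimensions. No prime $p\leq n/2$ can be left out. At every prime, Morava $K$-theory of height $h$ sees only ordinary Floer homology as soon as $2p^h\geq n+5$. Similar results hold for stably polarized Weinstein manifolds. There, away from primes bounded linearly in the dimension, the category over the sphere spectrum is determined by the ordinary wrapped Fukaya category.

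The main construction lifts a constructible sheaf of chain complexes to a sheaf of spectra with the same singular support. As a byproduct, the loop space of any finite complex splits stably into Moore spectra at almost all primes, which answers a question of McGibbon and Wilkerson on Steenrod operations.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed real analytic manifold of dimension $n\geq 1$, let $L\subset T^*X$ be an exact Lagrangian submanifold, and let $\bS$ be the sphere spectrum. Jin and Treumann \cite{JT} quantize $L$ by sheaves of spectra on $X$. The local input for this is a brane structure, and Jin \cite{J1,J2} proved that brane structures are classified by
\[
L\longrightarrow U/O\overset{BJ}{\longrightarrow} B\Pic(\bS).
\]
Since $L$ has dimension $n$, no stable stem beyond the $n$-th enters this map.

No such bound is visible for the spectrum of morphisms between two branes. It has a cell for each intersection point or Reeb chord, and the dimensions of these cells are not bounded in terms of $n$. A priori, any stable stem could occur in the attaching maps. So the following question lies behind the passage from $\bZ$ to $\bS$.

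\begin{question}
In a fixed dimension, at which primes and at which chromatic heights can Floer homotopy theory see more than Floer homology?
\end{question}

We show that for $T^*X$ the answer is the same as for a finite complex of dimension $n$, up to a small additive constant. We then extend this to Weinstein manifolds and deduce a splitting theorem for loop spaces. The next two subsections fix the language in which the results are stated.

\subsection{Sparse ring spectra and split modules}

\begin{definition}
Let $m\geq 2$. A connective $E_1$-ring $R$ is \emph{$m$-sparse} if $\pi_iR=0$ for $0<i\leq m$, and either $R$ is commutative with $\pi_0R$ a principal ideal domain, or $\pi_0R=\bF_p$.
\end{definition}

We always write $k=\pi_0R$. Given a $k$-module $H$, choose a free resolution $0\to k^{(J)}\to k^{(I)}\to H\to 0$. The \emph{Moore module} $M(H)$ is the cone of the corresponding map $R^{(J)}\to R^{(I)}$. An $R$-module $E$ is \emph{split} if
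\[
E\simeq\bigoplus_{j\in\bZ}\Sigma^jM(H_j).
\]
In that case $H_j\cong\pi_j(k\otimes_RE)$, so a split module is determined by its homology. There are two main examples.

\begin{itemize}
\item Let $N_d$ be the product of the primes $p<d/2+3$. The first $p$-torsion in $\pi_*\bS$ is in degree $2p-3$, so $\bS[1/N_d]$ is $(d+2)$-sparse. Its split modules are the wedges of Moore spectra of $\bZ[1/N_d]$-modules.
\item Connective Morava $K$-theory $k(h)$ at the prime $p$, with any $E_1$-structure \cite{Ang}, has $\pi_*k(h)=\bF_p[v_h]$ with $|v_h|=2p^h-2$. It is $(d+2)$-sparse if $2p^h\geq d+5$. Its split modules are the free ones.
\end{itemize}

\subsection{Floer homotopy types from sheaves}\label{subsec: intro Floer}

Throughout, $\Hom$ and $\End$ denote mapping spectra. A sheaf on $X$ is \emph{constructible} if it is locally constant along some subanalytic stratification; its stalks may be of any size. It is \emph{finite} if its stalks are also finite spectra. We say that a finite sheaf $\cF$ has \emph{width at most $n$} if $\End(\cF)$ is $(-n)$-connective.

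The sheaves coming from Lagrangians have width at most $n$. Indeed, for an embedded exact Lagrangian $L$ that is asymptotic to a Legendrian, the quantization functor of \cite{JT} is fully faithful. So a brane of rank one on $L$ gives a finite sheaf whose endomorphism spectrum is the Spanier--Whitehead dual of $L_+$. The objects that corepresent stalks and Morse groups also have width at most $n$ (Lemma \ref{lemma: pairs}). They play the part of cotangent fibers and linking disks.

Let $\Lambda\subset T^*X$ be a closed conic subanalytic Lagrangian containing the zero section. Let $\Shv_\Lambda(X)$ be the category of sheaves of spectra with singular support in $\Lambda$, and let $L_\Lambda$ be the left adjoint of its inclusion into all sheaves. The \emph{Floer homotopy type} of a pair of finite sheaves, stopped at $\Lambda$, is
\[
\cW_\Lambda(\cF_0,\cF_1)=\Hom(L_\Lambda\cF_0,L_\Lambda\cF_1).
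\]
If $\Lambda$ contains both singular supports, this is the unwrapped spectrum $\Hom(\cF_0,\cF_1)$. If $\Lambda$ is the zero section, it is the fully wrapped one. Over $\bZ$ this construction recovers partially wrapped Floer cohomology \cite{NZ,GPS}. Wrapped Floer homotopy types are usually infinite, and need not be bounded below.

\subsection{Statement of the main results}

\begin{thm}\label{thm: cotangent}
Let $\dim X=n$ and let $R$ be $(n+2)$-sparse.
\begin{itemize}
\item[(a)] Every constructible sheaf $F$ of $k$-module spectra on $X$ is of the form $k\otimes_R\sigma F$, where $\sigma F$ is a constructible sheaf of $R$-modules with the same singular support. All Morse groups of $\sigma F$ are split.
\item[(b)] If $\cF_0,\cF_1$ are finite sheaves of width at most $n$, then $R\otimes\cW_\Lambda(\cF_0,\cF_1)$ is split for every $\Lambda$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor: main}
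Let $E=\cW_\Lambda(\cF_0,\cF_1)$ be as in Theorem \ref{thm: cotangent} (b).
\begin{itemize}
\item[(i)] After inverting the primes $p<n/2+3$, the spectrum $E$ is a wedge of Moore spectra.
\item[(ii)] If $2p^h\geq n+5$, then $K(h)_*E\cong K(h)_*\otimes H_*(E;\bF_p)$, and the Milnor operation $Q_h$ acts by zero on $H_*(E;\bF_p)$.
\end{itemize}
\end{cor}

Both bounds are sharp up to the additive constants. For suitable $X$, (i) fails if any prime $p\leq n/2$ is not inverted, and (ii) fails if $2p^h<n$ (Subsection \ref{subsec: sharp}).

The result also applies to action windows. Here it can be stated without sheaves.

\begin{thm}\label{thm: gf}
Let $S:X\times\bR^N\to\bR$ be a smooth generating function of an embedded Lagrangian in $T^*X$, equal to a nondegenerate quadratic form outside a compact set. For regular values $a<b$, the suspension spectrum of $\{S\leq b\}/\{S\leq a\}$ is a wedge of Moore spectra after inverting $N_{n+1}$.
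\end{thm}

Next let $W$ be a finite type Weinstein manifold of dimension $2n$ with a stable polarization, that is, a stable isomorphism $TW\cong\rho\otimes\bC$ for a real vector bundle $\rho$. For a commutative ring spectrum $R$, let $\fSh(W;R)$ be the Nadler--Shende category of microsheaves on its core \cite{Sh,NS}. For a discrete ring, the compact objects form the opposite of the split-closed wrapped Fukaya category \cite{GPS}. Call an object of $\fSh(W;\bS)$ \emph{geometric} if it is of one of two kinds:
\begin{itemize}
\item it corepresents a microstalk, and so corresponds to a cocore;
\item it has finite microstalks and a $(-n)$-connective endomorphism spectrum, as does the object of a compact exact Lagrangian with a brane of rank one.
\end{itemize}
Put $d=2n+1$. If $\rho$ is trivial, one may put $d=n+1$ instead.

\begin{thm}\label{thm: Weinstein}
With this notation, the following hold.
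\begin{itemize}
\item[(a)] If $R$ is $(d+2)$-sparse, then $R\otimes\Hom(\cF_0,\cF_1)$ is split for all geometric $\cF_0,\cF_1$. If $R$ is also commutative, every object of $\fSh(W;k)$ lifts to $\fSh(W;R)$.
\item[(b)] If $R$ is $(2d+2)$-sparse, then $R\otimes\THH(\fSh(W;\bS))$ is split.
\item[(c)] Let $N=N_{3d}$, and let $W'$ be another such manifold with the same $d$. Every $\bZ[1/N]$-linear equivalence $\fSh(W;\bZ[1/N])\simeq\fSh(W';\bZ[1/N])$ lifts to an equivalence
\[
\fSh(W;\bS[1/N])\simeq\fSh(W';\bS[1/N]).
\]
\end{itemize}
\end{thm}

The spectrum in (b) is the sheaf-theoretic lift of symplectic cohomology. By (c), Weinstein manifolds with equivalent wrapped Fukaya categories can be told apart by their spectral categories only at small primes.

The last result concerns classical homotopy theory.

\begin{thm}\label{thm: loops}
Let $Z$ be a connected finite complex of dimension at most $d$, with $d\geq 1$.
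\begin{itemize}
\item[(a)] If $R$ is $(d+2)$-sparse, then $R\otimes\Sigma^\infty_+\Omega Z$ is split. The same holds for the homotopy fiber of any map to $Z$ from a finite complex of dimension at most $d$.
\item[(b)] If $R$ is $(2d+2)$-sparse, then $R\otimes\Sigma^\infty_+\mathrm{Map}(S^1,Z)$ is split.
\end{itemize}
In particular, for $p\geq d/2+3$ the space $\Omega Z$ is stably a $p$-local wedge of Moore spectra, and all reduced powers $\mathcal P^i$, $i>0$, vanish on $H^*(\Omega Z;\bF_p)$.
\end{thm}

\subsection{Strategy of the proof}

Constructible sheaves for a triangulation of $X$ are diagrams on a poset of dimension $n$. One would like to lift such a diagram from $k$ to $R$ cell by cell. This fails at first sight, because the diagram has cells in arbitrarily distant degrees.

We therefore lift the diagram together with its Whitehead filtration. A filtered map can only send the part of degree $j$ into parts of degree at least $j$, so the long attaching maps are excluded from the start. Measured against the filtration, the cells occupy only $n+2$ consecutive dimensions, and in that range $R$ and $k$ agree. Forgetting the filtration gives a functor $\sigma$.

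The filtered lift does not respect singular supports, and the Whitehead filtration is not exact. Both defects vanish when the filtration is forgotten, by a nilpotence statement (Lemma \ref{lemma: nilpotence}). It remains to show that the geometric objects lie in the image of $\sigma$. For Lagrangians this follows from the bound on the width. For their wrappings it follows because $\sigma$ commutes with localization.

\subsection{Related results and future work}

Floer homotopy theory goes back to \cite{CJS}. We use only its sheaf-theoretic form, and make no comparison with the constructions by flow categories. Phenomena at small primes do occur: for example, Ward \cite{Wa} gives a Weinstein manifold whose wrapped Fukaya category has no lift to $\bS$. Bai and C\^ot\'e \cite{BC} showed that the dimension of a Weinstein manifold bounds the Rouquier dimension of its wrapped Fukaya category, which is a different way in which dimension limits complexity.

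The closest work in homotopy theory is on Franke's algebraicity conjecture \cite{Fr}, proved by Patchkoria and Pstr\k{a}gowski \cite{PP}; see also \cite{BSS}. From it we take the idea of combining a Whitehead filtration with a bound on homological dimension. Those results give equivalences with algebraic categories at a bounded height, and they apply to diagrams of $K(h)$-modules. For $\bS[1/N]$ there is no such equivalence. What we construct is a one-sided inverse to reduction, whose image contains the objects that come from geometry.

McGibbon and Wilkerson \cite{MW} asked whether the reduced powers act trivially on the cohomology of the loop space of a finite complex at almost all primes. Anick showed that the homology can have torsion at every prime \cite{An1}, so Moore spectra cannot be avoided. He also decomposed $\Omega Z$ as a product at large primes when there is no torsion \cite{An2}. As far as we know, the general case of the question was open. Theorem \ref{thm: loops} is a stable statement, and does not prove Anick's conjectural unstable decomposition.

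We do not treat Weinstein manifolds without a stable polarization. The multiples of $n$ in Theorem \ref{thm: Weinstein} are probably not optimal.

\section{Background and results on filtered modules}\label{sec: filtered}

In this section $R$ is $m$-sparse, modules are left modules, and $(-)_k$ stands for $k\otimes_R-$. We write $[-,-]$ for homotopy classes of maps. The fiber of $R\to k$ is an $(m+1)$-connective bimodule $I$. We use two elementary facts.

First, the lowest homotopy group of a bounded below $R$-module $E$ is also the lowest homotopy group of $E_k$. So $E$ is $a$-connective if $E_k$ is. In particular, a map of bounded below modules is an equivalence if its reduction to $k$ is one.

Second, the long exact sequence of the cone defining $M(H)$ gives
\begin{equation}\label{eq: Moore}
M(H)_k\simeq H,\qquad \pi_iM(H)=0\quad\text{for }0<i\leq m.
\end{equation}

\subsection{Filtered diagrams and their cells}

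Let $\Fil(R)=\Fun(\bZ^{op},\Mod_R)$. An object $Y$ is a sequence $\cdots\to Y^{i+1}\to Y^i\to\cdots$, and its \emph{underlying module} is $|Y|=\varinjlim_{i\to-\infty}Y^i$. For a module $E$, let $E\lng j\rng$ be the filtered module that is $\Sigma^jE$ in levels $i\leq j$, with identity maps, and zero in levels $i>j$.

Fix a finite poset $P$, which may be a point. For $x\in P$, let $h_x\in\Fun(P,\Sp)$ corepresent evaluation at $x$. Thus $h_x(y)=\bS$ if $x\leq y$, and $h_x(y)=0$ otherwise. For $Y\in\Fun(P,\Fil(R))$ we have
\begin{equation}\label{eq: corep}
\Hom(h_x\otimes R\lng j\rng,Y)=\Sigma^{-j}Y(x)^j.
\end{equation}

\begin{definition}
A \emph{cell of dimension $s$} is an object $\Sigma^sh_x\otimes R\lng j\rng$, for any $x$ and $j$. We say $Y$ \emph{has cells in $[a,b]$} if it is obtained by finitely many extensions from arbitrary direct sums of cells with dimensions in $[a,b]$. We say $Y$ is \emph{connective} if $Y(x)^i$ is $i$-connective for all $x$ and $i$.
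\end{definition}

An object with cells in $[0,b]$ is connective. The same definitions apply over $k$.

\begin{lemma}\label{lemma: lifting}
\begin{itemize}
\item[(a)] Let $Y$ have cells in $[a,b]$ and let $Y'$ be connective. Then $[Y,Y']\to[Y_k,Y'_k]$ is surjective if $b\leq m+1$, and bijective if $b\leq m$.
\item[(b)] Let $Z\in\Fun(P,\Fil(k))$ have cells in $[0,b]$ with $b\leq m+2$. Then $Z\simeq Y_k$ for some $Y$ with cells in $[0,b]$. If $Z$ has finitely many cells, so does $Y$.
\item[(c)] A map of connective objects is an equivalence if its reduction is one.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The fiber of $\Hom(Y,Y')\to\Hom(Y,Y'_k)=\Hom_k(Y_k,Y_k')$ is $\Hom(Y,I\otimes_RY')$. By (\ref{eq: corep}) it is $(m+1-b)$-connective.

(b) Sums of cells lift. Suppose $Z$ is the cone of a map $\Sigma^{-1}Z''\to Z'$, where $Z'$ and $Z''$ have been lifted. The source has cells in $[-1,b-1]$, so the map lifts by (a). Take the cone of the lift.

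(c) Each $Y(x)^i$ is bounded below, so the first fact above applies.
\end{proof}

Applying the lemma to objects $E\lng 0\rng$ gives the same statements for unfiltered modules. In particular, $M(H)$ does not depend on the resolution, up to equivalence.

\subsection{The Whitehead filtration}

For a $k$-module spectrum $C$, let $\tau C\in\Fil(k)$ be given by $(\tau C)^i=\tau_{\geq i}C$. This is an additive functor that preserves direct sums, and $|\tau C|=C$. Since $k$ is a principal ideal domain, $C\simeq\bigoplus_j\Sigma^j\pi_jC$. Hence
\begin{equation}\label{eq: T}
\tau C\simeq T(C)_k,\qquad\text{where}\quad T(C)=\bigoplus_{j\in\bZ}M(\pi_jC)\lng j\rng .
\end{equation}
The filtered module $T(C)$ has cells in $[0,1]$, and $|T(C)|$ is split.

We apply $\tau$ to diagrams objectwise. If $Z\in\Fun(P,\Fil(k))$ is connective, the maps $Z^i\to|Z|$ factor canonically through the $i$-connective covers. This gives a map
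\begin{equation}\label{eq: canonical}
Z\longrightarrow\tau|Z|
\end{equation}
that induces the identity of $|Z|$.

\subsection{Filtered modules with few layers of cells}

Here $P$ is a point. The underlying module of a filtered module need not be bounded below, so the next lemma does not follow from the Hurewicz theorem.

\begin{lemma}\label{lemma: nilpotence}
Let $Y\in\Fil(R)$ have cells in $[0,b]$, where $1\leq b\leq m+1$. If $|Y|_k=0$, then $|Y|=0$.
\end{lemma}

\begin{proof}
The cone of $Y^i\to|Y|$ is a finite extension of sums of modules $\Sigma^{j+s}R$ with $j<i$ and $s\leq b$. Since $|Y|_k=0$, the reduction of this cone is $\Sigma Y^i_k$. So the groups $H^i_j=\pi_jY^i_k$ vanish for $j>i+b-2$. The group $H^i_{i+b-2}$ is a finite extension of submodules of free modules, so it is free. Also $H^i_j=0$ for $j<i$, since $Y$ is connective.

Consider
\[
E^i=\bigoplus_{j=i}^{i+b-2}\Sigma^jM(H^i_j),
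\]
where the top summand is a free module. All cells of $E^i$ have dimension at most $i+b-2$. By Lemma \ref{lemma: lifting} (a) and (c), an equivalence $E^i_k\simeq Y^i_k$ lifts to an equivalence $E^i\simeq Y^i$.

The structure map $Y^i\to Y^{i-1}$ is now a finite matrix, with entries
\[
\Sigma^jM(H^i_j)\longrightarrow\Sigma^{j'}M(H^{i-1}_{j'}).
\]
Suppose $j'<j$. The cells of the source have dimensions between $j$ and $i+b-2$, and $j'\geq i-1$. So the entry is null provided that $\pi_tM(H^{i-1}_{j'})=0$ for $1\leq t\leq b-1$. This holds by (\ref{eq: Moore}).

Thus every structure map is triangular, and so is every composite of them. The summands of $Y^i$ have $j\geq i$, and those of $Y^{i-b}$ have $j'<i$. Hence $Y^i\to Y^{i-b}$ is null for all $i$, and $\pi_*|Y|=\varinjlim\pi_*Y^i=0$.
\end{proof}

\begin{prop}\label{prop: split}
If $Y\in\Fil(R)$ has cells in $[a,a+m]$ for some $a$, then $|Y|$ is split.
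\end{prop}

\begin{proof}
After a suspension we may take $a=0$. Put $C=|Y|_k$. By (\ref{eq: T}) and Lemma \ref{lemma: lifting} (a), the map (\ref{eq: canonical}) for $Y_k$ lifts to a map $Y\to T(C)$. Its cone has cells in $[0,m+1]$, and the underlying module of the cone has zero reduction. By Lemma \ref{lemma: nilpotence}, $|Y|\simeq|T(C)|$.
\end{proof}

\section{The functor $\sigma$ out of the category of diagrams}\label{sec: sigma}

Let $P$ be a finite poset of dimension at most $d\geq1$. This means that every chain $x_0<\cdots<x_s$ has $s\leq d$. The skeleta of the bar construction give every diagram $Y$ on $P$, with values in a presentable stable category, a finite filtration with graded pieces
\begin{equation}\label{eq: bar}
\bigoplus_{x_0<\cdots<x_s}\Sigma^sh_{x_s}\otimes Y(x_0),\qquad 0\leq s\leq d.
\end{equation}
In particular, if all values of $Y\in\Fun(P,\Fil(R))$ have cells in $[0,b]$, then $Y$ has cells in $[0,b+d]$.

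In Subsections \ref{subsec: def sigma}--\ref{subsec: localization} we assume that $R$ is $m$-sparse with $m\geq d+2$.

\subsection{Definition of $\sigma$}\label{subsec: def sigma}

Let $F\in\Fun(P,\Mod_k)$. By (\ref{eq: T}) and (\ref{eq: bar}), $\tau F$ has cells in $[0,d+1]$. Using Lemma \ref{lemma: lifting} (b), choose $\wt F$ with cells in $[0,d+1]$ and an equivalence $\wt F_k\simeq\tau F$.

For $f:F\to F'$, Lemma \ref{lemma: lifting} (a) shows that $\tau f$ has a lift $\wt f:\wt F\to\wt F'$, unique up to homotopy. So
\[
\sigma F=|\wt F|,\qquad \sigma f=|\wt f|
\]
defines an additive functor from the homotopy category of $\Fun(P,\Mod_k)$ to that of $\Fun(P,\Mod_R)$. It comes with a natural isomorphism $(\sigma F)_k\cong F$. By Lemma \ref{lemma: lifting} (a) and (c), the equivalence $T(F(x))_k\simeq\tau F(x)$ lifts to
\begin{equation}\label{eq: values}
T(F(x))\simeq\wt F(x).
\end{equation}
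So the values of $\wt F$ have cells in $[0,1]$.

Call $G\in\Fun(P,\Mod_R)$ \emph{algebraic} if it is equivalent to some $\sigma F$. Then $G\simeq\sigma(G_k)$.

\begin{lemma}\label{lemma: recognition}
Let $Y\in\Fun(P,\Fil(R))$ have cells in $[0,m+1]$, and suppose that each $Y(x)$ has cells in $[0,m]$. Then $|Y|$ is algebraic.
\end{lemma}

\begin{proof}
Put $F=|Y|_k$. The map $Y_k\to\tau F$ of (\ref{eq: canonical}) lifts to $Y\to\wt F$. At each $x$, its cone satisfies the hypotheses of Lemma \ref{lemma: nilpotence}. Hence $|Y|\simeq\sigma F$.
\end{proof}

\begin{prop}\label{prop: exact}
The functor $\sigma$ preserves direct sums, and $\Cone(\sigma f)\simeq\sigma(\Cone f)$ for every map $f$. In particular $\sigma(\Sigma^jF)\simeq\Sigma^j\sigma F$ for all $j\in\bZ$.
\end{prop}

\begin{proof}
The map $\bigoplus_\alpha\wt{F_\alpha}\to\wt{\bigoplus_\alpha F_\alpha}$ is a map of connective objects whose reduction is an equivalence. So it is an equivalence.

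The cone of $\wt f$ has cells in $[0,d+2]$, and its values have cells in $[0,2]$. Its underlying diagram is $\Cone(\sigma f)$, which has reduction $\Cone f$. Now apply Lemma \ref{lemma: recognition}. The last assertion follows by taking $f:F\to0$.
\end{proof}

\subsection{Diagrams of small width}

A diagram $\cF\in\Fun(P,\Sp)$ is \emph{finite} if its values are finite spectra. By (\ref{eq: bar}) it is then a finite extension of shifts of the $h_x$. So $\Hom(\cF,-)$ commutes with colimits and with base change. As for sheaves, $\cF$ has \emph{width at most $w$} if $\End(\cF)$ is $(-w)$-connective. For example, a finite extension of objects $\Sigma^sh_x$ with $0\leq s\leq w$ has width at most $w$, because its values are connective.

\begin{prop}\label{prop: width}
Let $\cF$ be finite of width at most $d$. Then there is an equivalence $R\otimes\cF\to\sigma(k\otimes\cF)$ that reduces to the identity.
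\end{prop}

\begin{proof}
Put $G=\sigma(k\otimes\cF)$ and $H=\Hom(\cF,G)$. The values of $G$ are bounded below by (\ref{eq: values}), so the $R$-module $H$ is bounded below. Its reduction is $k\otimes\End(\cF)$, which is $(-d)$-connective. Hence $H$ is $(-d)$-connective.

The fiber $I\otimes_RH$ of $H\to H_k$ is therefore connective, and $\pi_0H\to\pi_0H_k$ is onto. Lift the identity of $k\otimes\cF$ to a map $R\otimes\cF\to G$. At each $x$ this is a map of bounded below modules whose reduction is an equivalence.
\end{proof}

\begin{prop}\label{prop: Hom}
Let $\cF$ be finite of width at most $d$, and let $G$ be algebraic. Then the $R$-module $\Hom(\cF,G)$ is split.
\end{prop}

\begin{proof}
Write $F_0=k\otimes\cF$ and $G=\sigma F$.

\emph{Case 1: $R$ is commutative.} For $Y,Y'\in\Fun(P,\Fil(R))$, define $\underline{\Hom}(Y,Y')\in\Fil(R)$ by
\[
\underline{\Hom}(Y,Y')^i=\Hom_R(Y,(Y')^{\bullet+i}).
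\]
It is exact in $Y$. For $Y=h_x\otimes R\lng j\rng$ it is $\Sigma^{-j}Y'(x)^{\bullet+j}$, and this operation on $Y'(x)$ takes $R\lng l\rng$ to $R\lng l-j\rng$.

The values of $F_0$ are perfect, so $\wt F_0$ has finitely many cells, with dimensions in $[0,d+1]$. Induction over these cells, with (\ref{eq: values}), shows two things. First, $\underline{\Hom}(\wt F_0,\wt F)$ has cells in $[-d-1,1]$. Second, the natural map from its underlying module to $\Hom_R(\sigma F_0,\sigma F)$ is an equivalence. The latter module is $\Hom(\cF,G)$ by Proposition \ref{prop: width}. Since $d+2\leq m$, Proposition \ref{prop: split} applies.

\emph{Case 2: $k=\bF_p$.} By Proposition \ref{prop: width}, we may fix equivalences $\Sigma^jR\otimes\cF\simeq\sigma(\Sigma^jF_0)$ that reduce to the identity. Applying $\sigma$ to morphisms gives homomorphisms
\[
[\Sigma^jF_0,F]\longrightarrow\pi_j\Hom(\cF,\sigma F).
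\]
They are natural in $F$, and they are sections of reduction. They extend to a natural map
\[
\theta_F:\pi_*R\otimes_k\pi_*\Hom_k(F_0,F)\longrightarrow\pi_*\Hom(\cF,\sigma F).
\]
A basis of $\pi_*\Hom_k(F_0,F)$ realizes $\theta_F$ by a map from a free $R$-module, and the reduction of that map is an equivalence. So it suffices to show that $\theta_F$ is bijective.

If $F$ is bounded below, both modules are bounded below, and we are done. In general, put $F_i=\tau_{\geq i}F$. By (\ref{eq: values}) and the uniqueness of lifts, $\sigma F_i(x)\to\sigma F(x)$ is the inclusion of the summands of degree at least $i$. So $\sigma F$ is the mapping telescope of the $\sigma F_i$ as $i\to-\infty$. Since $\cF$ is finite, $\theta_F=\varinjlim\theta_{F_i}$, which is bijective.
\end{proof}

\subsection{Compatibility with localization}\label{subsec: localization}

Let $\cK$ be a set of finite diagrams. In $\Fun(P,\Mod_R)$, let $\lng\cK\rng_R$ be the localizing subcategory generated by the objects $R\otimes K$, $K\in\cK$. Let $\cK_R^\perp$ consist of those $G$ with $\Hom(K,G)=0$ for all $K\in\cK$. Every $G$ sits in a unique fiber sequence
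\begin{equation}\label{eq: localization}
\Gamma_\cK G\longrightarrow G\longrightarrow L_\cK G,\qquad \Gamma_\cK G\in\lng\cK\rng_R,\quad L_\cK G\in\cK_R^\perp .
\end{equation}
The objects $K$ are compact, so both subcategories are preserved by colimits and by base change. Hence $\Gamma_\cK$ and $L_\cK$ commute with colimits and with base change.

\begin{prop}\label{prop: localization}
Suppose that every $K\in\cK$ has width at most $d$. Then $\sigma$ takes $\lng\cK\rng_k$ into $\lng\cK\rng_R$, and $\cK_k^\perp$ into $\cK_R^\perp$. Moreover, if $G$ is algebraic, then so are $\Gamma_\cK G$ and $L_\cK G$.
\end{prop}

\begin{proof}
By Proposition \ref{prop: exact}, the objects $F$ with $\sigma F\in\lng\cK\rng_R$ form a localizing subcategory. It contains each $k\otimes K$ by Proposition \ref{prop: width}. This proves the first inclusion.

Let $F\in\cK_k^\perp$ and $K\in\cK$. The module $\Hom(K,\sigma F)$ has zero reduction, and it is split by Proposition \ref{prop: Hom}. So it is zero, which proves the second inclusion.

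Finally let $G=\sigma F$. By Proposition \ref{prop: exact} there is a fiber sequence $\sigma\Gamma_\cK F\to G\to\sigma L_\cK F$. By the two inclusions, it is the sequence (\ref{eq: localization}).
\end{proof}

\subsection{Categories with a presentation of bounded dimension}

\begin{definition}
A \emph{presentation of dimension $d$} consists of a finite poset $P$ of dimension at most $d$, and two sets $\cK\subset\cG$ of finite diagrams on $P$ of width at most $d$. The category it presents over $R$ is
\[
\cC_R=\lng\cG\rng_R\cap\cK_R^\perp .
\]
\end{definition}

The category $\cC_R$ is generated by the compact objects $L_\cK(R\otimes K)$, $K\in\cG$. The functor $\Pi_R=L_\cK\Gamma_\cG$ preserves colimits, takes values in $\cC_R$, and is the identity on $\cC_R$.

\begin{thm}\label{thm: abstract}
Let $\cC$, $\cC'$ have presentations of dimension $d$.
\begin{itemize}
\item[(a)] Let $R$ be $(d+2)$-sparse. Then $\sigma$ takes $\cC_k$ into $\cC_R$. For finite diagrams $\cF_0,\cF_1$ of width at most $d$, the module $R\otimes\Hom(L_\cK\cF_0,L_\cK\cF_1)$ is split.
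\item[(b)] Let $R$ be $(2d+2)$-sparse. Then $R\otimes\THH(\cC_\bS)$ is split.
\item[(c)] Let $R$ be commutative and $(3d+2)$-sparse. Every $k$-linear colimit preserving functor $\Phi:\cC_k\to\cC'_k$ lifts to an $R$-linear colimit preserving functor $\Phi_R:\cC_R\to\cC'_R$. Up to isomorphism, the lifts respect composition and identities. In particular, equivalences lift to equivalences.
\end{itemize}
\end{thm}

\begin{proof}
(a) The first statement is contained in Proposition \ref{prop: localization}. For the second,
\[
R\otimes\Hom(L_\cK\cF_0,L_\cK\cF_1)\simeq\Hom(\cF_0,L_\cK(R\otimes\cF_1)).
\]
The diagram $L_\cK(R\otimes\cF_1)$ is algebraic by Propositions \ref{prop: width} and \ref{prop: localization}. Now use Proposition \ref{prop: Hom}.

For (b) and (c) we use kernels. For commutative $R$, an $R$-linear colimit preserving functor $\Psi:\Fun(P,\Mod_R)\to\Fun(P',\Mod_R)$ is the same as a diagram $\cE$ on $P^{op}\times P'$, with $\cE(x,y)=\Psi(R\otimes h_x)(y)$. This poset has dimension at most $2d$, so the previous subsections apply to it.

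The composition $\cE'\circ\cE$ is a coend over the middle variable. Its value at $(x,z)$ has a finite filtration with graded pieces
\begin{equation}\label{eq: convolution}
\bigoplus_{y_0<\cdots<y_s}\Sigma^s\cE(x,y_0)\otimes_R\cE'(y_s,z),\qquad 0\leq s\leq d.
\end{equation}
Likewise, the trace of a kernel $\cE$ on $P^{op}\times P$ has a finite filtration with graded pieces
\begin{equation}\label{eq: trace}
\bigoplus_{x_0<\cdots<x_s}\Sigma^s\cE(x_s,x_0),\qquad 0\leq s\leq d.
\end{equation}

\emph{Step 1: the projector is algebraic.} Let $\cE_\Pi$ be the kernel of $\Pi_\bS$. We claim that $R\otimes\cE_\Pi$ is algebraic whenever $R$ is $(2d+2)$-sparse.

The kernel $\Delta$ of the identity has values $\bS$ or $0$. So it has width at most $2d$, by (\ref{eq: bar}). Let $h^x$ be the corepresentable diagrams on $P^{op}$. Put $\cK'=\{h^x\boxtimes K: x\in P,\ K\in\cK\}$, and define $\cG'$ in the same way. These diagrams have width at most $d$.

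A kernel $\cE$ lies in $(\cK')^\perp$ exactly when every $\cE(x,-)$ lies in $\cK^\perp$. It lies in $\lng\cK'\rng$ if every $\cE(x,-)$ lies in $\lng\cK\rng$, by (\ref{eq: bar}) in the first variable. The same holds for $\cG$. Therefore $\cE_\Pi=L_{\cK'}\Gamma_{\cG'}\Delta$, and the claim follows from Propositions \ref{prop: width} and \ref{prop: localization}.

\emph{Step 2: proof of} (b). The spectrum $\THH(\cC_\bS)$ is the trace of the identity of $\cC_\bS$. By cyclicity of the trace, it is the trace of $\cE_\Pi$. By Step 1, $R\otimes\cE_\Pi$ underlies a filtered diagram whose values have cells in $[0,1]$. By (\ref{eq: trace}), the coend of that diagram has cells in $[0,d+1]$. Its underlying module is $R\otimes\THH(\cC_\bS)$, which is thus split by Proposition \ref{prop: split}.

\emph{Step 3: proof of} (c). Give $\Fil(R)$ the Day convolution. Then $R\lng i\rng\otimes R\lng j\rng=R\lng i+j\rng$, and $|-|$ is symmetric monoidal and preserves colimits.

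Let $\cE,\cE'$ be composable kernels over $k$. By (\ref{eq: convolution}), the values of $\wt{\cE'}\circ\wt\cE$ have cells in $[0,d+2]$. By (\ref{eq: bar}), the diagram itself has cells in $[0,3d+2]$. Lemma \ref{lemma: recognition} now gives
\begin{equation}\label{eq: composition}
\sigma\cE'\circ\sigma\cE\simeq\sigma(\cE'\circ\cE).
\end{equation}

Given $\Phi$, let $\cE_\Phi$ be the kernel of $\Phi\circ\Pi_k$. Then $\cE_{\Psi\Phi}\simeq\cE_\Psi\circ\cE_\Phi$. By Step 1, $\sigma\cE_{\mathrm{id}}$ is the kernel of $\Pi_R$. Take $\Psi$ to be the identity of $\cC'_k$. Then (\ref{eq: composition}) shows that the functor with kernel $\sigma\cE_\Phi$ is unchanged by composing with $\Pi'_R$. So it takes values in $\cC'_R$.

Let $\Phi_R$ be the restriction of this functor to $\cC_R$. It reduces to $\Phi$. By (\ref{eq: composition}) we have $(\Psi\Phi)_R\simeq\Psi_R\Phi_R$, and by Step 1 we have $\mathrm{id}_R\simeq\mathrm{id}$.
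\end{proof}

\section{Stratified Morse theory and the splitting of Floer homotopy types}

\subsection{Morse groups as finite diagrams}

We recall three standard facts from \cite{GM}, \cite[Chapter 8]{KS} and \cite[\S4]{GPS}. They hold for sheaves of spectra and of $R$-modules; see \cite{JT}.

\begin{itemize}
\item[(S1)] A closed conic subanalytic Lagrangian in $T^*X$ is contained in $\Lambda_\fS$, the union of the conormal bundles of the simplices, for some subanalytic Whitney triangulation $\fS$. We may choose $\fS$ so that finitely many given constructible sheaves are $\fS$-constructible.
\item[(S2)] Let $P$ be the poset of simplices of $\fS$. Taking sections over open stars identifies $\fS$-constructible sheaves with diagrams on $P$.
\item[(S3)] Let $\xi$ be a smooth point of $\Lambda_\fS$, with a chosen stratified Morse function. There is a pair $A'\subset A$ of compact subanalytic subsets of $X$ such that the Morse group at $\xi$ of every $\fS$-constructible $F$ is $\Gamma(A,A';F)$. The singular support of $F$ is the closure of the set of $\xi$ where the Morse group is nonzero.
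\end{itemize}

In (S3), the pair is the local Morse data, and does not depend on the coefficients. Another Morse function changes the Morse group by a suspension. The dependence in families is described by the $J$-homomorphism \cite{J1}, but one choice at each $\xi$ is enough here.

\begin{lemma}\label{lemma: pairs}
For every compact subanalytic pair $A'\subset A$ in $X$, the functor $\Gamma(A,A';-)$ on $\fS$-constructible sheaves is corepresented by a finite diagram $K_{A,A'}$ of width at most $n$.
\end{lemma}

\begin{proof}
Choose a triangulation refining $\fS$ in which $A$ and $A'$ are subcomplexes, and filter $A$ by its skeleta relative to $A'$. An open $s$-simplex $e\subset A\setminus A'$ lies in a simplex $x$ of $\fS$, and contributes
\[
\Gamma_c(e;F)\simeq\Sigma^{-s}F(x)=\Hom(\Sigma^sh_x,F).
\]
So the functor is corepresented by a finite extension of objects $\Sigma^sh_x$ with $0\leq s\leq n$.
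\end{proof}

Let $\Lambda\subset\Lambda_\fS$ be a closed conic Lagrangian, and let $\cK(\Lambda)$ be the set of the $K_{A,A'}$ for the smooth points of $\Lambda_\fS$ outside $\Lambda$. By (S3),
\begin{equation}\label{eq: Shv}
\Shv_\Lambda(X;R)=\cK(\Lambda)_R^\perp,
\end{equation}
and $L_\Lambda=L_{\cK(\Lambda)}$ on $\fS$-constructible sheaves. Taking $\cG=\cK(\Lambda)\cup\{h_x\}_{x\in P}$, we get a presentation of dimension $n$ of $\Shv_\Lambda(X)$. So all three parts of Theorem \ref{thm: abstract} apply to this category.

\subsection{Cotangent bundles}

\begin{proof}[Proof of Theorem \ref{thm: cotangent}]
(a) Choose $\fS$ for which $F$ is constructible, and form $\sigma F$. By Lemma \ref{lemma: pairs} and Proposition \ref{prop: Hom}, each Morse group of $\sigma F$ is split. Its reduction is the corresponding Morse group of $F$. A split module vanishes exactly when its reduction does, so the singular supports agree by (S3).

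(b) Choose $\fS$ adapted to $\Lambda$, $\cF_0$ and $\cF_1$. Then use (\ref{eq: Shv}) and Theorem \ref{thm: abstract} (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: main}]
For (i), take $R=\bS[1/N_n]$. For (ii), take $R=k(h)$. Then $k(h)_*E$ is free over $\bF_p[v_h]$ on $H_*(E;\bF_p)$, and inverting $v_h$ gives the formula. In particular $k(h)_*E\to H_*(E;\bF_p)$ is onto. The operation $Q_h$ is the first $k$-invariant of $k(h)$, up to a unit, so it vanishes on the image of this map.
\end{proof}

\subsection{Generating functions}

\begin{proof}[Proof of Theorem \ref{thm: gf}]
A $C^\infty$-small, compactly supported change of $S$ keeps the Lagrangian embedded. It also preserves the homotopy type of the pair of sublevel sets. So we may assume that $S$ is analytic near a large compact set containing all its fiberwise critical points. Let $L$ be the Lagrangian.

Choose $c$ so that $a$, $b$ and all fiberwise critical values lie in $(-c,c)$. Put
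\[
\cF=\pi_*\bS_{\{-c<S\leq t\}},\qquad \pi:X\times\bR^N\times\bR_t\longrightarrow X\times\bR_t .
\]
This is the usual sheaf of a generating function. It is constructible with finite stalks, vanishes for $t\leq-c$, and is constant in $t$ for $t\geq c$. Away from the zero section, its singular support is the conic lifting of $L$, along which it has microlocal rank one.

Since $L$ is compact, exact and embedded, Guillermou's theorem \cite[Part 12]{Gui} gives
\[
\mathrm{Ext}^*(\bZ\otimes\cF,\bZ\otimes\cF)\cong H^*(L;\bZ).
\]
Restrict $\cF$ to $X\times[-c,c]$, and extend by zero along an embedding of the interval in a circle. This does not change the endomorphisms. We obtain a finite sheaf on the closed $(n+1)$-manifold $X\times S^1$. Its endomorphism spectrum is finite, with homology in degrees $[-n,0]$. So it has width at most $n$.

Let $R=\bS[1/N_{n+1}]$. By Lemma \ref{lemma: pairs} and Propositions \ref{prop: width} and \ref{prop: Hom}, the module
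\[
R\otimes\Gamma(X\times[a,b],X\times\{a\};\cF)
\]
is split. The spectrum of relative sections is the Spanier--Whitehead dual of $\{S\leq b\}/\{S\leq a\}$. Finally, the dual of a finite wedge of Moore spectra of finitely generated modules is again such a wedge.
\end{proof}

\subsection{Weinstein manifolds}

After a deformation, the core of $W$ is subanalytic \cite[\S7]{GPS}. Choose a real vector bundle $\nu$ of rank $r$ with $\rho\oplus\nu$ stably trivial. Since $W$ has the homotopy type of an $n$-complex, we can take $r=n$. If $\rho$ is trivial, we can take $r=0$. In both cases $d=n+r+1$.

The bundle $TW\oplus(\nu\otimes\bC)$ is trivial. By Gromov's $h$-principle and general position, the core thickened by the disk bundle of $\nu$ embeds as a singular Legendrian in $\bR^{2d-1}\subset S^*S^d$. The category $\fSh(W;R)$ is the category of microsheaves on this Legendrian \cite{Sh,NS}. We use the following result, known as doubling or antimicrolocalization.

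\begin{thm}[{\cite{NS}; see also \cite[\S\S6.6, 7]{GPS} and \cite{KL}}]\label{thm: doubling}
There is a closed conic subanalytic Lagrangian $\Lambda\subset T^*S^d$, the union of the zero section and the cone over a double of the thickened core, with the following property. For every commutative ring spectrum $R$, microlocalization along one sheet of the double,
\[
\mu:\Shv_\Lambda(S^d;R)\longrightarrow\fSh(W;R),
\]
has a fully faithful left adjoint $w$. The sheaf $w\cF$ vanishes on a nonempty open set. Its Morse groups at nonzero covectors of $\Lambda$ are suspensions of microstalks of $\cF$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm: Weinstein}]
Choose a triangulation of $S^d$ adapted to $\Lambda$, and let $\cK=\cK(\Lambda)$. Let $\cG$ consist of $\cK$ together with the objects $K_{A,A'}$ that compute the Morse groups on the chosen sheet.

The microstalk of $\mu F$ is the corresponding Morse group of $F$. By adjunction, $w$ takes the object corepresenting a microstalk to a suspension of $L_\cK(R\otimes K_{A,A'})$. These corepresenting objects generate $\fSh(W;R)$, because a microsheaf whose microstalks all vanish is zero. Since $w$ is fully faithful and preserves colimits, it identifies $\fSh(W;R)$ with the category $\cC_R$ presented by $(P,\cK,\cG)$.

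We claim that $w$ takes each geometric object to $L_\cK\cF'$, for a finite diagram $\cF'$ of width at most $d$. For objects of the first kind, we have just seen this.

Let $\cF$ be of the second kind. The sheaf $w\cF$ has finite Morse groups at nonzero covectors, and it vanishes on an open set. Each stalk is reached from that open set by growing a ball through finitely many Morse-theoretic transitions. So $w\cF$ is finite. Moreover $\End(w\cF)=\End(\cF)$ is $(-n)$-connective, and $L_\cK w\cF=w\cF$. This proves the claim.

All three parts of the theorem now follow from Theorem \ref{thm: abstract}.
\end{proof}

\begin{remark}
Suppose that the wrapped Fukaya category of $W$ vanishes over $\bZ$. By Theorem \ref{thm: Weinstein} (a), the endomorphism spectrum of each cocore vanishes after inverting $N_d$. It is also $K(h)$-acyclic whenever $2p^h\geq d+5$. So $\fSh(W;\bS)$ can be detected by only finitely many Morava $K$-theories, and the list depends only on $\dim W$.
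\end{remark}

\subsection{Sharpness}\label{subsec: sharp}

The constant sheaf $\bS_X$ has width at most $n$. Its Floer homotopy type with itself is the dual of $X_+$.

If $2p\leq n$, take $X=\mathbf{CP}^p\times T^{n-2p}$. The operation $\mathcal P^1$ (or $Sq^2$, if $p=2$) is nonzero on $H^2(X;\bF_p)$. So the dual of $X_+$ is not a wedge of Moore spectra at $p$.

If $2p^h<n$, take the product of the lens space $S^{2p^h+1}/(\bZ/p)$ with a torus. Then $Q_h$ is nonzero on $H^1(X;\bF_p)$.

Thus Corollary \ref{cor: main} leaves undecided only the cases $n<2p<n+6$ in (i), and $n\leq2p^h<n+5$ in (ii).

\begin{remark}
The bound on the width cannot be dropped. Let $C$ be the cone of $\alpha_1\in\pi_{2p-3}\bS$, where $2p\geq n+6$. Let $\cF$ be the cotangent fiber in the fully wrapped category of $T^*S^n$. Then $\Hom(C\otimes\cF,\bS_{S^n})$ is the dual of $C$, which does not split at $p$. By Theorem \ref{thm: cotangent} (b), no embedded exact Lagrangian with a rank one brane represents $C\otimes\cF$. By contrast, over $\bZ$ and for large $n$, every finite complex of free abelian groups tensored with a cotangent fiber is represented by a Lagrangian disk \cite{LS}.
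\end{remark}

\section{Applications to loop spaces}

\begin{proof}[Proof of Theorem \ref{thm: loops}]
We may assume that $Z$ is a finite simplicial complex of dimension at most $d$. Let $P$ be its poset of simplices. Local systems on $Z$ are the diagrams on $P$ in which every arrow is an equivalence. They form the category $\cK^\perp$, where
\[
\cK=\{\Cone(h_y\to h_x):x<y\}.
\]
These diagrams have width at most $1$. With $\cG=\cK\cup\{h_x\}_{x\in P}$, we obtain a presentation of dimension $d$.

Let $f:A\to Z$ be a map from a finite complex of dimension at most $d$. We may assume that $f$ is simplicial. Let $P_A$ be the poset of simplices of $A$, and put
\[
K_A=\varinjlim_{a\in P_A^{op}}h_{f(a)}.
\]
By the bar construction, $K_A$ is a finite extension of objects $\Sigma^sh_x$ with $0\leq s\leq d$. So it has width at most $d$.

On local systems, $L_\cK K_A$ corepresents $F\mapsto\Gamma(A;f^*F)$. Hence it is the image of the constant local system under the left adjoint of $f^*$. Its stalk at $x$ is therefore
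\[
\Hom(L_\cK h_x,L_\cK K_A)\simeq\Sigma^\infty_+\mathrm{hofib}_x(f).
\]
Theorem \ref{thm: abstract} (a) now gives part (a). The loop space is the case where $A$ is a point.

Part (b) follows from Theorem \ref{thm: abstract} (b). Indeed, local systems on $Z$ are modules over $\Sigma^\infty_+\Omega Z$, and the topological Hochschild homology of this ring is $\Sigma^\infty_+\mathrm{Map}(S^1,Z)$ \cite[Lemma IV.3.1]{NSch}.

For the last assertion, take $R=\bS[1/N_d]$ and localize at $p\geq d/2+3$. The mod $p$ cohomology of a Moore spectrum lies in two adjacent degrees, while $\mathcal P^i$ raises degree by $2i(p-1)$. So $\mathcal P^i$ vanishes on each wedge summand.
\end{proof}

\end{document}
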